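\documentclass[abstract=true,a4paper]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[top=2.2cm,bottom=3cm]{geometry}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Ver}{\mathcal{V}}
\newcommand{\Mean}{\mathbb{M}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cemb}{\overset{c}{\hookrightarrow}}
\DeclareMathOperator{\Hom}{Hom}

\title{The Isomorphic Classification of Spaces of\\
Continuously Differentiable Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

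\begin{document}
\maketitle

\begin{abstract}
The Banach spaces $C^k([0,1]^n)$ with $k=0$ or $n=1$ are all isomorphic to one
another. By a theorem of Grothendieck and Henkin, none of the remaining spaces is
isomorphic to them. We settle the problem of whether these remaining spaces can be
told apart: if $n\ge2$ and $k\ge1$, then $C^k([0,1]^n)$ is isomorphic to
$C^l([0,1]^m)$ only when $m=n$ and $l=k$. In particular, $C^1([0,1]^2)$ is isomorphic
neither to $C^1([0,1]^3)$ nor to $C^2([0,1]^2)$. The same holds on compact manifolds.

More generally, we show that the number of partial derivatives of top order is monotone
under complemented embeddings. The proof represents an embedding and its left inverse by
matrix-valued kernels, and derives a pointwise chain rule for them. When the two numbers
agree, the structure theorem of De~Philippis and Rindler and a compensated compactness
argument produce a linear map between two Veronese cones, from which the number of
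variables can be read off.
\end{abstract}

\noindent\textbf{Keywords:} Spaces of smooth functions, Isomorphic classification,
Complemented subspaces, Representing kernels, Compensated compactness.

\smallskip
\noindent\textbf{MSC (2020) classification:} 46E15, 46B03, 47B38, 28B05.

\section{Introduction}

Let $I=[0,1]$, and let $C^k(I^n)$ be the Banach space of $k$ times continuously
differentiable functions on the cube $I^n$, where $n\ge1$ and $k\ge0$. A classical
question of Banach space theory asks how much of the pair $(n,k)$ is retained by the
linear topological structure of this space. For continuous functions the number of
variables is lost, and for functions of one variable the order of smoothness is lost.
We show that in every other case both parameters can be recovered.

We first recall the known facts that frame the question; a survey is given
in~\cite{PW}.

\subsection{A short account of the classification problem}

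For Banach spaces $\mathbf X$ and $\mathbf Y$, we write $\mathbf X\cong\mathbf Y$ if they
are isomorphic. We write $\mathbf X\cemb\mathbf Y$ if $\mathbf X$ is isomorphic to a
complemented subspace of $\mathbf Y$. Equivalently, there are bounded linear maps
$S:\mathbf X\to\mathbf Y$ and $T:\mathbf Y\to\mathbf X$ with $TS=\id$. We denote by
\[
  N(n,k):=\binom{n+k-1}{k}
\]
the number of partial derivatives of order exactly $k$ in $n$ variables. Thus $N(n,k)=1$
if $n=1$ or $k=0$, and $N(n,k)\ge2$ otherwise.

Borsuk observed that $C^k(I)\cong C(I)$ (see \cite{Banach}), and Milyutin~\cite{Milyutin}
proved that $C(I^n)\cong C(I)$. In the opposite direction,
Grothendieck~\cite{Grothendieck} and Henkin~\cite{Henkin} showed that smoothness in
several variables does lead to a different space. Together, these results give
\begin{equation}\label{eq:Known}
  C^k(I^n)\cong C(I)\qquad\Longleftrightarrow\qquad N(n,k)=1 .
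\end{equation}
They leave open the following question:
\begin{quote}
  Are the spaces $C^k(I^n)$ with $n\ge2$ and $k\ge1$ pairwise non-isomorphic?
\end{quote}
To our knowledge, no two of them have been distinguished in the literature. Note that
their subspaces cannot separate them: by the Banach--Mazur theorem, each of them
contains an isomorphic copy of every separable Banach space.

\subsection{Our contributions}

All results below hold for both real and complex scalars.

\subsubsection{An obstruction to complemented embeddings}

Our first result says that $N(n,k)$ is monotone with respect to $\cemb$, and that the
dimension is monotone among spaces with the same value of $N$.

\begin{thm}\label{thm:Complemented}
  Let $n\ge2$, $k\ge1$, $m\ge1$ and $l\ge0$, and suppose that $C^k(I^n)\cemb C^l(I^m)$.
  Then:
  \begin{enumerate}[label=(\roman*)]
    \item $N(n,k)\le N(m,l)$;
    \item if $N(n,k)=N(m,l)$, then $n\le m$.
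  \end{enumerate}
\end{thm}

\begin{proof}
  Combine Lemma~\ref{lem:Reduction} with Theorem~\ref{thm:Main}.
\end{proof}

For example, $C^1(I^{n+1})$ is not isomorphic to a complemented subspace of $C^1(I^n)$,
and $C^{k+1}(I^2)$ is not isomorphic to a complemented subspace of $C^k(I^2)$. Part~(ii)
is needed for coincidences such as $N(3,1)=N(2,2)=3$.

\subsubsection{The classification}

Applying Theorem~\ref{thm:Complemented} in both directions answers the question above.

\begin{thm}\label{thm:Classification}
  Let $n,m\ge1$ and $k,l\ge0$. Then $C^k(I^n)\cong C^l(I^m)$ if and only if
  \[
    (n,k)=(m,l)\qquad\text{or}\qquad N(n,k)=N(m,l)=1 .
  \]
\end{thm}

\begin{proof}
  The condition is sufficient by \eqref{eq:Known}. Conversely, suppose that the spaces are
  isomorphic and that, say, $N(n,k)\ge2$. Theorem~\ref{thm:Complemented}(i) gives
  $N(m,l)\ge N(n,k)\ge2$, so the theorem also applies with the two spaces interchanged.
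  Part~(i) now gives $N(n,k)=N(m,l)$, and Part~(ii), used twice, gives $n=m$. Since
  $n\ge2$, the number $N(n,k)$ is strictly increasing in $k$. Hence $k=l$.
\end{proof}

The shape of the domain plays no role in this.

\begin{cor}\label{cor:Manifolds}
  Let $M$ and $M'$ be nonempty compact smooth manifolds, with or without boundary, of
  dimensions $n\ge2$ and $m\ge1$. If $k\ge1$ and $C^k(M)\cong C^l(M')$, then $n=m$ and
  $k=l$.
\end{cor}

\begin{proof}
  By Lemma~\ref{lem:Manifolds}, each of $C^k(I^n)$ and $C^l(I^m)$ embeds complementably
  in the other. The preceding proof used nothing more.
\end{proof}

The converse of Corollary~\ref{cor:Manifolds} is due to Mityagin~\cite{Mityagin}.

\subsection{Related literature}

The theorem of Grothendieck and Henkin has been strengthened in several ways.
Henkin~\cite{Henkin} ruled out uniform homeomorphisms, and Kislyakov~\cite{Kislyakov}
proved that $C^k(I^n)$ with $n\ge2$ and $k\ge1$ is not even a quotient of a $C(K)$-space.
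His method combines the Sobolev embedding with the theory of absolutely summing
operators. It was developed further by Kwapie\'n and Pe{\l}czy\'nski~\cite{KP}, and it
was extended to anisotropic spaces and to spaces defined by general differential
expressions in \cite{PS,KMS}. These works compare a space of smooth functions with
$C(K)$-spaces, or with spaces that have some unconditional structure. The properties
they detect are shared by all the spaces that we wish to separate. For polydisc algebras,
the analogous dimension problem was solved by Bourgain~\cite{Bourgain}, with different
methods.

Our proof uses several known ideas. Representing an operator by a measurable family of
measures, and studying the atomic part of this family, is a standard technique for $L^1$
and $C(K)$; see in particular Kalton~\cite{Kalton}. Testing an operator on plane waves is
in the spirit of the averaging argument of \cite{Grothendieck}, and the passage from
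plane waves to atoms is Wiener's theorem \cite{Katznelson}.
Proposition~\ref{prop:Veronese} is an averaged form of the quadratic theorem of
compensated compactness of Murat and Tartar \cite{Murat,Tartar}. The only deep result that
we quote in the proof of Theorem~\ref{thm:Complemented} is the structure theorem of
De~Philippis and Rindler~\cite{DPR}. We apply it to several measures at once, as they do
in their proof of the converse of Rademacher's theorem. It enters only in Part~(ii).

The main new step is Proposition~\ref{prop:ChainRule}. By inserting cutoffs
\emph{between} the two factors of the identity $TS=\id$, we turn this operator identity
into a pointwise identity between finite matrices.

\subsection{Outline}

Section~\ref{sec:General} introduces the spaces of top-order derivatives and the kernels
of operators between them. We show there that, apart from a negligible set, the atoms of
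such a kernel map amplitudes of plane waves to amplitudes of plane waves.

In Section~\ref{sec:Main}, we consider two operators whose product is the identity up to
finite rank. We prove the chain rule for their kernels, which gives the inequality
$N(n,k)\le N(m,l)$, and then treat the case of equality.

Section~\ref{sec:Transfer} carries these results over to functions on cubes and on
manifolds. Two routine arguments, one on measurability and one from linear algebra, are
given in the appendices.

\subsection{Notation}

In Sections~\ref{sec:General} and~\ref{sec:Main}, scalars are complex. Operators are
bounded and linear, and measures are Borel measures of finite total variation, except for
Lebesgue measure on $\R^n$. We write $|\lambda|$ for the variation of a measure
$\lambda$, and $\widehat\lambda(\xi):=\int e^{i\xi\cdot x}\,d\lambda(x)$. The interior of
a cube $X$ is $X^\circ$. The words ``almost every'' refer to Lebesgue measure unless
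another measure is named.

We let $V_{n,k}:=\CC^{N(n,k)}$, with coordinates indexed by the $\alpha\in\N_0^n$ with
$|\alpha|=k$ and with the Euclidean norm. For $g\in C^k(I^n)$ and $\xi\in\R^n$, we set
\[
  D^kg:=(\partial^\alpha g)_{|\alpha|=k}
  \qquad\text{and}\qquad
  \xi^{[k]}:=(\xi^\alpha)_{|\alpha|=k},
\]
so that $D^ke^{i\xi\cdot x}=i^k e^{i\xi\cdot x}\,\xi^{[k]}$. The \emph{Veronese cone} is
\[
  \Ver_{n,k}:=\{c\,\xi^{[k]}\colon c\in\CC,\ \xi\in\R^n\}.
\]
It spans $V_{n,k}$, because distinct monomials are linearly independent. For $\xi\ne0$,
we let $P_k(\xi)$ be the orthogonal projection of $V_{n,k}$ onto $(\xi^{[k]})^\perp$. It
depends continuously on $\xi/|\xi|$.

In integrals of matrix-valued objects, the factors are multiplied in the order in which
they are written.

\section{General results on operators between spaces of derivatives}
\label{sec:General}

\noindent\textbf{Convention:} In this section and the next, we fix $n,m\ge1$ and
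$k,l\ge0$, and write
\[
  X:=I^n,\qquad Y:=I^m,\qquad V:=V_{n,k},\qquad W:=V_{m,l}.
\]

\subsection{Spaces of derivatives and their kernels}

\begin{defn}
  The \emph{spaces of top-order derivatives} are
  \[
    E:=\{D^kg\colon g\in C^k(X)\}\subset C(X;V)
    \quad\text{and}\quad
    F:=\{D^lf\colon f\in C^l(Y)\}\subset C(Y;W),
  \]
  with the supremum norm. For $u\in E$, we let $Ju$ be the unique $g\in C^k(X)$ with
  $D^kg=u$ whose derivatives of order less than $k$ vanish at the origin. The
  corresponding map $F\to C^l(Y)$ is also denoted by $J$.
\end{defn}

By Taylor's formula, $J$ is bounded. Hence $E$ and $F$ are Banach spaces. Moreover,
$\id-JD^k$ maps $C^k(X)$ into the polynomials of degree less than $k$, so it has finite
rank.

The space $E$ is in general not stable under multiplication by smooth functions, but the
defect is compact.

\begin{lem}\label{lem:Commutator}
  For $\psi\in C^\infty(X)$, the operator
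  \[
    R_\psi:E\to C(X;V),\qquad R_\psi u:=\psi u-D^k(\psi\,Ju),
  \]
  is compact. If $\psi\in C_c^\infty(X^\circ)$, then for all $u\in E$ and $\xi\neq0$,
  \begin{equation}\label{eq:Commutator}
    P_k(\xi)\int_X e^{-i\xi\cdot x}\,\psi u\,dx
    =P_k(\xi)\int_X e^{-i\xi\cdot x}\,R_\psi u\,dx .
  \end{equation}
  The same statements hold for $F$.
\end{lem}

\begin{proof}
  By the Leibniz rule, $R_\psi u$ involves only derivatives of $Ju$ of order less than
  $k$. Compactness thus follows from the Arzel\`a--Ascoli theorem. If $\psi$ has compact
  support in $X^\circ$, integration by parts shows that
  $\int e^{-i\xi\cdot x}D^k(\psi Ju)\,dx$ is a multiple of $\xi^{[k]}$.
\end{proof}

\begin{defn}\label{def:Kernel}
  A \emph{kernel} of an operator $S:E\to F$ is a family $(\nu_y)_{y\in Y}$ of
  $\Hom(V,W)$-valued measures on $X$ such that $\sup_y|\nu_y|(X)<\infty$, the maps
  $y\mapsto\nu_y(G)$ and $y\mapsto|\nu_y|(G)$ are Borel for every Borel set $G\subset X$,
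  and
  \[
    Su(y)=\int_X d\nu_y(x)\,u(x)\qquad\text{for all }u\in E\text{ and }y\in Y.
  \]
  Kernels of operators $F\to E$ and $E\to E$ are defined in the same way.
\end{defn}

\begin{lem}\label{lem:KernelExists}
  Every operator $S:E\to F$ has a kernel $(\nu_y)_{y\in Y}$. For any kernel, the map
  $(x,y)\mapsto\nu_y(\{x\})$ is Borel.
\end{lem}

\begin{proof}
  This is the Hahn--Banach theorem together with a measurable selection; see
  Appendix~\ref{app:Kernels}.
\end{proof}

A kernel is far from unique, since one can add measures that annihilate $E$. The next
lemma shows that this does not change its atoms.

\begin{lem}\label{lem:NoAtoms}
  Let $\lambda$ be a matrix-valued measure on $X$ with $\int d\lambda\,u=0$ for all
  $u\in E$. Then $\lambda(\{x\})=0$ for every $x\in X$.
\end{lem}

\begin{proof}
  Given $v\in V$, choose $g\in C_c^\infty(\R^n)$ with $D^kg(0)=v$. For $r>0$, the function
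  $u_r:=(D^kg)((\cdot-x)/r)$ is the top-order derivative of $r^kg((\cdot-x)/r)$, so its
  restriction to $X$ lies in $E$. The $u_r$ are uniformly bounded and tend pointwise to
  $\mathbf 1_{\{x\}}v$ as $r\to0$. By dominated convergence, $\lambda(\{x\})v=0$.
\end{proof}

\subsection{Averaging over plane waves}

To detect atoms, we average over large sets of frequencies that point in almost the same
direction. For a unit vector $\omega\in\R^n$ and an integer $j\ge2$, let
\[
  \mathcal B_j:=\{\xi\in\R^n\colon|\xi-j^2\omega|\le j\}
  \qquad\text{and}\qquad
  \Mean_j[\Phi]:=\frac1{\operatorname{vol}(\mathcal B_j)}\int_{\mathcal B_j}\Phi(\xi)\,d\xi .
\]
The vector $\omega$ will always be clear from the context. As $j\to\infty$, we have
$|\xi|\to\infty$ and $\xi/|\xi|\to\omega$, uniformly for $\xi\in\mathcal B_j$. We need
Wiener's theorem in the following form.

\begin{lem}\label{lem:Wiener}
  For complex measures $\lambda,\lambda'$ on $\R^n$,
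  \[
    \lim_{j\to\infty}\Mean_j\big[\widehat\lambda\,\big]=\lambda(\{0\})
    \qquad\text{and}\qquad
    \lim_{j\to\infty}\Mean_j\Big[\widehat\lambda\cdot\overline{\widehat{\lambda'}}\Big]
    =\sum_{x}\lambda(\{x\})\,\overline{\lambda'(\{x\})}.
  \]
\end{lem}

\begin{proof}
  The numbers $\Mean_j[e^{i\xi\cdot z}]$ have modulus at most one. They equal one for
  $z=0$. For $z\ne0$ they tend to zero, because the Fourier transform of the indicator of
  the unit ball vanishes at infinity. Integrate with respect to $d\lambda(z)$ for the
  first claim. For the second, put $z=x-x'$ and integrate with respect to
  $d\lambda(x)\,d\overline{\lambda'}(x')$.
\end{proof}

\subsection{Atoms preserve the Veronese cone}

For multi-indices $\alpha,\beta,\alpha',\beta'\in\N_0^m$ of length $l$ with
$\alpha+\beta=\alpha'+\beta'$, consider the form
\begin{equation}\label{eq:Forms}
  Q(w):=w_\alpha\overline{w_\beta}-w_{\alpha'}\overline{w_{\beta'}},\qquad w\in W .
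\end{equation}

\begin{lem}\label{lem:Quadrics}
  A vector $w\in W$ belongs to $\Ver_{m,l}$ if and only if $Q(w)=0$ for all forms
  \eqref{eq:Forms}.
\end{lem}

\begin{proof}
  This is the classical description of the Veronese variety by quadrics. We include the
  argument in Appendix~\ref{app:Quadrics}.
\end{proof}

\begin{prop}\label{prop:Veronese}
  Let $S:E\to F$ be an operator with kernel $(\nu_y)_{y\in Y}$, and set
  $A(x,y):=\nu_y(\{x\})$. There is a countable set $Z\subset X$ such that, for almost
  every $y\in Y$,
  \[
    A(x,y)\,\Ver_{n,k}\subset\Ver_{m,l}\qquad\text{for all }x\in X\setminus Z .
  \]
\end{prop}

\begin{rem*}
  The set $Z$ cannot be dispensed with. The rank-one operator $u\mapsto u_\alpha(x_0)\,w$,
  with $w\in F$, has an atom at $x_0$ whose range is spanned by $w(y)$.
\end{rem*}

\begin{proof}
  Let $Z$ be the set of atoms of the finite measure $\int_Y|\nu_y|\,dy$. It is countable,
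  and
  \begin{equation}\label{eq:OutsideZ}
    \text{for each }x\in X\setminus Z,\quad A(x,y)=0\text{ for almost every }y .
  \end{equation}
  Fix a unit vector $\omega\in\R^n$ and real-valued functions $\psi\in C^\infty(X)$ and
  $\chi\in C_c^\infty(Y^\circ)$. For $\xi\in\R^n$, define
  \[
    a_\xi(y):=\int_{Z}\psi(x)e^{i\xi\cdot x}\,d\nu_y(x)\,\omega^{[k]},
    \qquad
    h_\xi(y):=\int_{X\setminus Z}\psi(x)e^{i\xi\cdot x}\,d\nu_y(x)\,\omega^{[k]} .
  \]
  These functions are bounded uniformly in $\xi$ and $y$. We extend functions on $Y$ by
  zero, and let $\mathcal P$ be the Fourier multiplier on $L^2(\R^m;W)$ with symbol
  $P_l(\zeta)$. It is an orthogonal projection. Put $z_\xi:=\mathcal P(\chi h_\xi)$.

  \medskip\noindent
  \textbf{Step 1} \emph{(The $z_\xi$ approach a compact set):}
  The function $u_\xi:=D^k\big((i|\xi|)^{-k}\psi\,e^{i\xi\cdot x}\big)$ belongs to $E$. By
  the Leibniz rule,
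  \[
    \sup_{\xi\in\mathcal B_j}\big\|u_\xi-\psi\,e^{i\xi\cdot x}\omega^{[k]}\big\|_\infty
    \longrightarrow0\qquad(j\to\infty).
  \]
  So the $u_\xi$ are uniformly bounded, and
  $\sup_{\xi\in\mathcal B_j}\|Su_\xi-a_\xi-h_\xi\|_\infty\to0$.

  Lemma~\ref{lem:Commutator} for $F$ gives
  $\mathcal P(\chi\,Su_\xi)=\mathcal P(R_\chi Su_\xi)$, and shows that these functions lie
  in a compact subset of $L^2$. The functions
  \[
    a_\xi=\sum_{x\in Z}e^{i\xi\cdot x}\,\psi(x)\,A(x,\cdot)\,\omega^{[k]}
  \]
  also lie in a compact subset of $L^2$. Indeed, $\sum_{x\in Z}|A(x,y)|$ is bounded in $y$,
  so by dominated convergence the tails of the series tend to zero in $L^2$, uniformly in
  $\xi$. Consequently there is a compact set $\mathcal K\subset L^2(\R^m;W)$ with
  \begin{equation}\label{eq:NearCompact}
    \sup_{\xi\in\mathcal B_j}\operatorname{dist}(z_\xi,\mathcal K)\longrightarrow0 .
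  \end{equation}

  \medskip\noindent
  \textbf{Step 2} \emph{(The $z_\xi$ tend to zero on average):}
  Let $\varphi\in L^2(\R^m;W)$. By Fubini's theorem,
  $\langle z_\xi,\varphi\rangle=\langle h_\xi,\chi\mathcal P\varphi\rangle
  =\widehat\lambda(\xi)$, where $\lambda$ is the complex measure on $X$ given by
  \[
    \lambda(G):=\int_Y\Big\langle\int_{G\setminus Z}\psi\,d\nu_y\,\omega^{[k]},\
    (\chi\mathcal P\varphi)(y)\Big\rangle\,dy .
  \]
  By \eqref{eq:OutsideZ}, $\lambda$ has no atoms. Lemma~\ref{lem:Wiener} therefore gives
  $\Mean_j[|\langle z_\xi,\varphi\rangle|^2]\to0$. It follows that
  $\Mean_j[\|\Pi z_\xi\|_{L^2}^2]\to0$ for each orthogonal projection $\Pi$ of finite rank.
  Given $\eps>0$, we can use \eqref{eq:NearCompact} to choose $\Pi$ such that
  $\|z_\xi-\Pi z_\xi\|_{L^2}\le\eps$ for all $\xi\in\mathcal B_j$ and all large $j$. Hence
  \begin{equation}\label{eq:MeanZero}
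    \Mean_j\big[\|z_\xi\|_{L^2}^2\big]\longrightarrow0 .
  \end{equation}

  \medskip\noindent
  \textbf{Step 3} \emph{(Passing to the atoms):}
  Let $Q$ be one of the forms \eqref{eq:Forms}. For $w\in W$ and $\zeta\ne0$, the vector
  $w-P_l(\zeta)w$ lies in $\Ver_{m,l}$, where $Q$ vanishes. Thus
  $|Q(w)|\le4\,|w|\,|P_l(\zeta)w|$, and Plancherel's theorem yields
  \[
    \Big|\int_Y\chi^2\,Q(h_\xi)\,dy\Big|\le4\,\|\chi h_\xi\|_{L^2}\,\|z_\xi\|_{L^2}.
  \]
  By \eqref{eq:MeanZero}, the mean of the right-hand side over $\mathcal B_j$ tends to
  zero. On the other hand, for each $y$, Lemma~\ref{lem:Wiener} shows that
  \[
    \Mean_j\big[Q(h_\xi(y))\big]\longrightarrow
    q(y):=\sum_{x\in X\setminus Z}\psi(x)^2\,Q\big(A(x,y)\,\omega^{[k]}\big).
  \]
  By dominated convergence, $\int\chi^2q\,dy=0$. Since $\chi$ was arbitrary, $q=0$ almost
  everywhere.

  Now let $\psi$ range over the polynomials with rational coefficients, $\omega$ over a
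  countable dense subset of the sphere, and $Q$ over the forms \eqref{eq:Forms}. For $y$
  outside a single null set, each of the finite measures
  \[
    \sum_{x\in X\setminus Z}Q\big(A(x,y)\,\omega^{[k]}\big)\,\delta_x
  \]
  annihilates all the squares $\psi^2$, and is therefore zero. By continuity in $\omega$,
  we get $Q(A(x,y)\omega^{[k]})=0$ for all unit vectors $\omega$, all $x\notin Z$ and all
  $Q$. Lemma~\ref{lem:Quadrics} completes the proof.
\end{proof}

\section{Proof of the obstruction for spaces of derivatives}
\label{sec:Main}

\subsection{Main result}

The aim of this section is the following version of Theorem~\ref{thm:Complemented}. Its
proof is completed in Section~\ref{sub:Completion}.

\begin{thm}\label{thm:Main}
  Let $n\ge2$ and $k\ge1$. Suppose that $S:E\to F$ and $T:F\to E$ are operators such that
  $TS-\id$ has finite rank. Then:
  \begin{enumerate}[label=(\roman*)]
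    \item $\dim V\le\dim W$;
    \item if $\dim V=\dim W$, then some linear isomorphism $V\to W$ maps $\Ver_{n,k}$ into
          $\Ver_{m,l}$, and $n\le m$.
  \end{enumerate}
\end{thm}

We keep the hypotheses of the theorem for the rest of the section. Fix kernels
$(\nu_y)_{y\in Y}$ of $S$ and $(\mu_x)_{x\in X}$ of $T$. We use them in different ways.
From the first kernel we retain the atoms
\[
  A(x,y):=\nu_y(\{x\})\in\Hom(V,W).
\]
From the second we form a $\Hom(W,V)$-valued measure on $X\times Y$, namely
\[
  \mu(G):=\int_X\mu_x\big(\{y\colon(x,y)\in G\}\big)\,dx,
\]
and we write $d\mu=B\,d|\mu|$ with a bounded Borel function $B:X\times Y\to\Hom(W,V)$.
The $X$-marginal of $|\mu|$ is at most a constant times Lebesgue measure. In particular,
\begin{equation}\label{eq:NullSets}
  |\mu|(G\times Y)=0\qquad\text{for every Borel null set }G\subset X .
\end{equation}

\subsection{A chain rule for kernels}

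Suppose for a moment that $k=l=1$, and that $S$ and $T$ are induced by composition with
smooth maps $\sigma:Y\to X$ and $\tau:X\to Y$. Then $TS=\id$ amounts to
$\sigma\circ\tau=\id$, and $n\le m$ follows from the chain rule. The next result is a
substitute for this argument that applies to arbitrary operators.

\begin{prop}\label{prop:ChainRule}
  There is a bounded Borel function $c:X\times Y\to\CC$ such that
  \[
    B(x,y)\,A(x,y)=c(x,y)\,\id_V\quad\text{for $|\mu|$-almost every }(x,y),
    \qquad\text{and}\qquad\int c\,d|\mu|=1 .
  \]
\end{prop}

\begin{proof}
  \textbf{Step 1} \emph{(The integral of $BA$):}
  The measures $K_x(G):=\int_Yd\mu_x(y)\,\nu_y(G)$ satisfy $TSu(x)=\int dK_x\,u$ for all
  $u\in E$ and $x\in X$. Since $TS-\id$ has finite rank, the Hahn--Banach theorem gives
  $u_1,\dots,u_r\in E$ and $V^*$-valued measures $\lambda_1,\dots,\lambda_r$ on $X$ with
  $TSu=u+\sum_{s}u_s\int d\lambda_s\,u$. So, for each $x$, the measure
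  \[
    K_x-\delta_x\,\id_V-\sum_{s=1}^ru_s(x)\,\lambda_s
  \]
  annihilates $E$. By Lemma~\ref{lem:NoAtoms}, we have $K_x(\{x\})=\id_V$ unless $x$ is
  one of the countably many atoms of $\lambda_1,\dots,\lambda_r$. Since
  $K_x(\{x\})=\int_Yd\mu_x(y)\,A(x,y)$, integration in $x$ gives
  \begin{equation}\label{eq:Total}
    \int_{X\times Y}BA\,d|\mu|=\id_V .
  \end{equation}

  \medskip\noindent
  \textbf{Step 2} \emph{(Testing on localized plane waves):}
  Fix $\psi\in C_c^\infty(X^\circ)$ and $\chi\in C^\infty(Y)$. The formula
  $\widetilde Th(x):=\int_Yd\mu_x\,h$ extends $T$ to an operator
  $\widetilde T:C(Y;W)\to L^\infty(X;V)$. For $\xi\ne0$, let
  \[
    v_\xi:=(\xi/|\xi|)^{[k]},
    \qquad
    e_\xi(x):=e^{i\xi\cdot x}v_\xi=D^k\big((i|\xi|)^{-k}e^{i\xi\cdot x}\big).
  \]
  The functions $e_\xi$ form a bounded subset of $E$. We study the vectors
  \[
    \Phi(\xi):=\int_Xe^{-i\xi\cdot x}\,\psi(x)\,\widetilde T(\chi\,Se_\xi)(x)\,dx\in V .
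  \]
  Write $\chi\,Se_\xi=w_\xi+R_\chi Se_\xi$, where the functions
  $w_\xi:=D^l(\chi\,JSe_\xi)$ form a bounded subset of $F$. Then
  $\widetilde Tw_\xi=Tw_\xi\in E$, so \eqref{eq:Commutator} gives
  \[
    P_k(\xi)\,\Phi(\xi)=P_k(\xi)\int_Xe^{-i\xi\cdot x}
    \big(R_\psi Tw_\xi+\psi\,\widetilde TR_\chi Se_\xi\big)\,dx .
  \]
  As $R_\psi$ and $R_\chi$ are compact, the functions in parentheses lie in a fixed
  compact subset of $L^1(X;V)$. The Riemann--Lebesgue lemma holds uniformly on such sets.
  Hence
  \begin{equation}\label{eq:Asymptotic}
    P_k(\xi)\,\Phi(\xi)\longrightarrow0\qquad\text{as }|\xi|\to\infty .
  \end{equation}

  \medskip\noindent
  \textbf{Step 3} \emph{(Averaging):}
  Inserting the two kernels, we find $\Phi(\xi)=\widehat\kappa(\xi)\,v_\xi$, where
  $\kappa$ is the $\Hom(V,V)$-valued measure on $\R^n$ defined by
  \[
    \kappa(G):=\int_X\psi(x)\int_Y\chi(y)\,d\mu_x(y)\,\nu_y\big(X\cap(x+G)\big)\,dx .
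  \]
  Its atom at the origin is
  \[
    H:=\kappa(\{0\})=\int_{X\times Y}\psi(x)\chi(y)\,B(x,y)A(x,y)\,d|\mu| .
  \]
  Let $\omega\in\R^n$ be a unit vector. The function $\widehat\kappa$ is bounded, and
  $\xi/|\xi|\to\omega$ uniformly on $\mathcal B_j$. Therefore Lemma~\ref{lem:Wiener} and
  \eqref{eq:Asymptotic} give
  \[
    P_k(\omega)\,H\,\omega^{[k]}
    =\lim_{j\to\infty}\Mean_j\big[P_k(\xi)\,\widehat\kappa(\xi)\,v_\xi\big]=0 .
  \]
  Thus each $\omega^{[k]}$ is an eigenvector of $H$. The eigenvalue depends continuously
  on $\omega$ and takes only finitely many values. Since $n\ge2$, the unit sphere is
  connected, so the eigenvalue is constant. As the vectors $\omega^{[k]}$ span $V$, the
  matrix $H$ is a multiple of $\id_V$.

  \medskip\noindent
  \textbf{Step 4} \emph{(Conclusion):}
  Put $c:=\operatorname{tr}(BA)/\dim V$. By Step~3, the measure $(BA-c\,\id_V)\,|\mu|$
  annihilates all products $\psi(x)\chi(y)$ as above. So it vanishes on
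  $X^\circ\times Y$, and hence everywhere by \eqref{eq:NullSets}. Taking the trace in
  \eqref{eq:Total} gives $\int c\,d|\mu|=1$.
\end{proof}

Let $Z\subset X$ be the countable set that Proposition~\ref{prop:Veronese} associates
with $S$, and define the Borel set
\begin{equation}\label{eq:Omega}
  \Omega:=\big\{(x,y)\in(X^\circ\setminus Z)\times Y\colon
  B(x,y)A(x,y)\text{ is invertible}\big\}.
\end{equation}
Proposition~\ref{prop:ChainRule} and \eqref{eq:NullSets} show that
\begin{equation}\label{eq:OmegaPositive}
  |\mu|(\Omega)>0 .
\end{equation}

\subsection{Absolute continuity in the case of equal dimensions}

We would like to apply Proposition~\ref{prop:Veronese} at a point of $\Omega$. But that
proposition excludes a null set of points $y$, and $\Omega$ could lie entirely above a
null set. This happens, for instance, when $T$ is induced by restriction to a face of the
cube. We now show that it cannot happen if $\dim V=\dim W$. We use the following special
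case of \cite[Theorem~1.1]{DPR}.

\begin{thm}[De Philippis--Rindler]\label{thm:DPR}
  Let $l\ge1$, and let $\mathcal A=\sum_{|\beta|=l}\mathcal A_\beta\,\partial^\beta$ with
  constant real matrices $\mathcal A_\beta\in\R^{p'\times p}$. Let $\Lambda$ be an
  $\R^p$-valued Radon measure on $\R^m$ with $\mathcal A\Lambda=0$ in the sense of
  distributions, and let $|\Lambda|^s$ be the singular part of $|\Lambda|$ with respect to
  Lebesgue measure. Then, for $|\Lambda|^s$-almost every $y$, there is a unit vector
  $\zeta\in\R^m$ with
  \[
    \sum_{|\beta|=l}\zeta^\beta\,\mathcal A_\beta\,\frac{d\Lambda}{d|\Lambda|}(y)=0 .
  \]
\end{thm}

The measures to which we apply this theorem come from the space
\[
  \Theta:=\Big\{\theta=(\theta_\alpha)_{|\alpha|=k}\in C_c^\infty(X^\circ;V^*)\colon
  \sum_{|\alpha|=k}\partial^\alpha\theta_\alpha=0\Big\},
\]
whose elements we regard as row vectors. Integration by parts gives
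\begin{equation}\label{eq:ThetaAnnihilates}
  \int_X\theta\,u\,dx=0\qquad\text{for all }\theta\in\Theta\text{ and }u\in E .
\end{equation}

\begin{lem}\label{lem:Peaks}
  For $x\in X^\circ$ and $\eta\in V^*$, there is a uniformly bounded sequence in $\Theta$
  that converges pointwise to $\mathbf 1_{\{x\}}\eta$.
\end{lem}

\begin{proof}
  By linearity, we may take $\eta$ to be the coordinate functional with index $\alpha$.
  Since $N(n,k)\ge2$, there is a multi-index $\alpha'\ne\alpha$ of length $k$. Choose
  $g\in C_c^\infty(\R^n)$ with $\partial^{\alpha'}g(0)=1$ and $\partial^\alpha g(0)=0$. Put
  $\theta_\alpha:=\partial^{\alpha'}g$ and $\theta_{\alpha'}:=-\partial^\alpha g$, and let
  all other components of $\theta$ be zero. Then $\theta(0)=\eta$. The functions
  $\theta((\cdot-x)/r)$ belong to $\Theta$ for small $r>0$, and they have the required
  limit as $r\to0$.
\end{proof}

\begin{prop}\label{prop:AbsCont}
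  Suppose that $\dim V=\dim W$. Then there is a Borel set $Y_0\subset Y$ of positive
  Lebesgue measure such that $\Omega_y:=\{x\colon(x,y)\in\Omega\}$ is nonempty for every
  $y\in Y_0$.
\end{prop}

\begin{proof}
  We have $l\ge1$, because $\dim W\ge2$. On $\Omega$, both $A$ and $B$ are invertible.

  Let $\varrho$ be the $Y$-marginal of $|\mu|$. By the disintegration theorem, there is a
  Borel family of probability measures $\pi_y$ on $X$ with
  $d|\mu|(x,y)=d\pi_y(x)\,d\varrho(y)$. Put
  \[
    Y_0:=\{y\in Y\colon\pi_y(\Omega_y)>0\}.
  \]
  By \eqref{eq:OmegaPositive}, $\varrho(Y_0)>0$. It thus suffices to prove that the
  singular part $\varrho^s$ of $\varrho$ satisfies $\varrho^s(Y_0)=0$.

  \medskip\noindent
  \textbf{Step 1} \emph{(Measures that satisfy a differential constraint):}
  For $\theta\in\Theta$, define
  \[
    L_\theta(y):=\int_X\theta(x)\,B(x,y)\,d\pi_y(x)\in W^* .
  \]
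  For $f\in C_c^\infty(\R^m)$, it follows from \eqref{eq:ThetaAnnihilates} that
  \[
    \int_YL_\theta\,D^lf\,d\varrho
    =\int_X\theta(x)\int_Yd\mu_x(y)\,D^lf(y)\,dx
    =\int_X\theta\;T\big(D^lf|_Y\big)\,dx=0 .
  \]
  Regarding $\varrho$ as a measure on $\R^m$, we obtain
  \begin{equation}\label{eq:Constraint}
    \sum_{|\beta|=l}\partial^\beta\big((L_\theta)_\beta\,\varrho\big)=0
    \qquad\text{on all of }\R^m .
  \end{equation}

  \medskip\noindent
  \textbf{Step 2} \emph{(Their densities span $W^*$ on $Y_0$):}
  Let $y\in Y_0$. Every point of $\Omega_y$ is an atom of $\nu_y$, so $\Omega_y$ is
  countable. Hence there is $x\in\Omega_y$ with $\pi_y(\{x\})>0$. The set
  $\{L_\theta(y)\colon\theta\in\Theta\}$ is a subspace of the finite-dimensional space
  $W^*$, and is therefore closed. By Lemma~\ref{lem:Peaks} and dominated convergence, it
  contains $\pi_y(\{x\})\,\eta\,B(x,y)$ for each $\eta\in V^*$. As $B(x,y)$ is invertible,
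  this subspace is all of $W^*$.

  Choose a sequence $(\theta_s)_{s\in\N}$ that is dense in $\Theta$ for the supremum norm.
  Then $Y_0\subset\bigcup_{r\ge1}Y_r$, where
  \[
    Y_r:=\{y\in Y\colon L_{\theta_1}(y),\dots,L_{\theta_r}(y)\text{ span }W^*\}.
  \]

  \medskip\noindent
  \textbf{Step 3} \emph{(Excluding the singular part):}
  Fix $r\ge1$. Let $L(y)$ be the real vector formed by the real and imaginary parts of
  $L_{\theta_1}(y),\dots,L_{\theta_r}(y)$, and put $\Lambda:=L\,\varrho$. The real and
  imaginary parts of \eqref{eq:Constraint} form a system $\mathcal A\Lambda=0$ as in
  Theorem~\ref{thm:DPR}. We have $|\Lambda|^s=|L|\,\varrho^s$ and
  $d\Lambda/d|\Lambda|=L/|L|$, and $L$ does not vanish on $Y_r$. So, for
  $\varrho^s$-almost every $y\in Y_r$, there is a unit vector $\zeta\in\R^m$ with
  \[
    L_{\theta_s}(y)\,\zeta^{[l]}=0\qquad\text{for all }s=1,\dots,r .
  \]
  Since $\zeta^{[l]}\ne0$, no point of $Y_r$ has this property. Thus $\varrho^s(Y_r)=0$
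  for all $r$, and so $\varrho^s(Y_0)=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:Main}}
\label{sub:Completion}

\begin{proof}
  \emph{Part (i).} By \eqref{eq:OmegaPositive}, the set $\Omega$ is nonempty. At any of its
  points, the map $A(x,y):V\to W$ is injective.

  \smallskip
  \emph{Part (ii).} By Proposition~\ref{prop:AbsCont}, there is a point $y\in Y_0$ at which
  the conclusion of Proposition~\ref{prop:Veronese} holds. Pick $x\in\Omega_y$. By
  \eqref{eq:Omega}, we have $x\notin Z$, and $A(x,y)$ is an isomorphism. It therefore maps
  $\Ver_{n,k}$ into $\Ver_{m,l}$.

  Since $k\ge1$, the map $[\xi]\mapsto[\xi^{[k]}]$ is a continuous injection of the real
  projective space $\R\mathrm P^{n-1}$ into the complex projective space of $V$. Indeed, if
  $\xi_i\ne0$, then $\xi_{i'}/\xi_i$ is the ratio of the coordinates
  $\xi_i^{k-1}\xi_{i'}$ and $\xi_i^k$. So the space of complex lines in $\Ver_{n,k}$ is
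  homeomorphic to $\R\mathrm P^{n-1}$. Likewise, as $l\ge1$, the space of complex lines in
  $\Ver_{m,l}$ is homeomorphic to $\R\mathrm P^{m-1}$. Hence $A(x,y)$ induces a continuous
  injection $\R\mathrm P^{n-1}\to\R\mathrm P^{m-1}$, and invariance of domain gives
  $n\le m$.
\end{proof}

\section{Application to spaces of smooth functions}
\label{sec:Transfer}

\subsection{Functions on cubes}

The following lemma reduces Theorem~\ref{thm:Complemented} to Theorem~\ref{thm:Main}.

\begin{lem}\label{lem:Reduction}
  If $C^k(I^n)\cemb C^l(I^m)$, over $\R$ or over $\CC$, then there are operators
  $S:E\to F$ and $T:F\to E$ such that $TS-\id$ has finite rank.
\end{lem}

\begin{proof}
  Let $S_0:C^k(I^n)\to C^l(I^m)$ and $T_0:C^l(I^m)\to C^k(I^n)$ be operators with
  $T_0S_0=\id$. In the real case, replace them by their complexifications. Put
  $S:=D^lS_0J$ and $T:=D^kT_0J$. Since $D^kJ=\id$ on $E$, we get
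  \[
    TS-\id=D^kT_0\,(JD^l-\id)\,S_0J ,
  \]
  and the middle factor has finite rank.
\end{proof}

\subsection{Functions on compact manifolds}

For Corollary~\ref{cor:Manifolds}, we need only the following standard fact.

\begin{lem}\label{lem:Manifolds}
  Let $M$ be a nonempty compact smooth manifold of dimension $n\ge1$, with or without
  boundary. Then $C^k(I^n)\cemb C^k(M)$ and $C^k(M)\cemb C^k(I^n)$.
\end{lem}

\begin{proof}
  Identify an interior coordinate patch of $M$ with $(-1,2)^n$. Reflecting in one variable
  at a time, as in \cite{Hestenes}, and multiplying by a cutoff gives a bounded linear
  extension operator $C^k(I^n)\to C^k(M)$. Restriction to $I^n$ is a left inverse.

  For the other direction, cover $M$ by finitely many charts $\phi_s$ whose images are
  pairwise disjoint, relatively open subsets of $I^n$. Boundary charts are placed along the
  relative interior of a face. Choose smooth real functions $\chi_s$, compactly supported
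  in the domains of the charts, with $\sum_s\chi_s^2=1$. With extension by zero understood,
  the operators
  \[
    S_0g:=\sum_s(\chi_s\,g)\circ\phi_s^{-1}
    \qquad\text{and}\qquad
    T_0f:=\sum_s\chi_s\cdot(f\circ\phi_s)
  \]
  satisfy $T_0S_0=\id$.
\end{proof}

\begin{rem*}
  1) Theorem~\ref{thm:Complemented} gives necessary conditions for a complemented
  embedding, and we do not claim that they are sufficient. For instance, it does not decide
  whether $C^1(I^2)\cemb C^2(I^2)$.

  2) The existence of kernels relies on the supremum norm. Our argument therefore says
  nothing about the corresponding question for the Sobolev spaces $W^{k,1}$.
\end{rem*}

\appendix

\section{Existence and measurability of kernels}
\label{app:Kernels}

\begin{proof}[Proof of Lemma~\ref{lem:KernelExists}]
  We construct each row of $\nu_y$ separately. So consider an operator $S:E\to C(Y)$, and
  assume that $\|S\|\le1$. Let $\mathcal M$ be the closed unit ball of $C(X;V)^*$ with the
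  weak-$*$ topology. It is compact and metrizable, and its elements are $V^*$-valued
  measures on $X$. The set
  \[
    \Gamma:=\Big\{(y,\lambda)\in Y\times\mathcal M\colon
    \int d\lambda\,u=Su(y)\text{ for all }u\in E\Big\}
  \]
  is compact. By the Hahn--Banach theorem, each of its sections $\Gamma_y$ is nonempty. If
  $U\subset\mathcal M$ is open, then $\{y\colon\Gamma_y\cap U\ne\emptyset\}$ is the
  projection of a $\sigma$-compact set, and hence Borel. The selection theorem of
  Kuratowski and Ryll-Nardzewski~\cite{KRN} states that a set-valued map with this property,
  whose values are nonempty closed subsets of a Polish space, has a Borel selection. We
  obtain a Borel map $y\mapsto\nu_y\in\Gamma_y$.

  Assemble the rows into matrix-valued measures $\nu_y$. Then $y\mapsto\int g\,d\nu_y$ is
  Borel for continuous $g$, and hence for all bounded Borel $g$ by the monotone class
  theorem. For open $G\subset X$, the number $|\nu_y|(G)$ is a supremum of pairings of
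  $\nu_y$ with a fixed countable family of continuous functions. So it is Borel in $y$, and
  Dynkin's lemma extends this to all Borel sets $G$.

  Finally, for any kernel,
  \[
    \nu_y(\{x\})=\lim_{j\to\infty}\int_X\max\{0,1-j|x'-x|\}\,d\nu_y(x') .
  \]
  Each integral on the right is continuous in $x$ and Borel in $y$, and therefore jointly
  Borel.
\end{proof}

\section{The quadrics that define the Veronese cone}
\label{app:Quadrics}

\begin{proof}[Proof of Lemma~\ref{lem:Quadrics}]
  If $w=c\,\zeta^{[l]}$ with $\zeta\in\R^m$, then
  $w_\alpha\overline{w_\beta}=|c|^2\zeta^{\alpha+\beta}$. So all the forms vanish at $w$.

  Conversely, suppose that they all vanish at some $w\ne0$. We may assume that $l\ge1$,
  since $\Ver_{m,0}=W$. The choice $(\alpha',\beta')=(\beta,\alpha)$ shows that all the
  products $w_\alpha\overline{w_\beta}$ are real. After multiplying $w$ by a nonzero
  scalar, we may thus assume that $w$ is real. Let $\mathbf e_1,\dots,\mathbf e_m$ be the
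  unit multi-indices, and define a symmetric tensor $t\in(\R^m)^{\otimes l}$ by
  \[
    t(i_1,\dots,i_l):=w_{\mathbf e_{i_1}+\dots+\mathbf e_{i_l}} .
  \]
  The hypothesis gives $t(i,\mathbf p)\,t(i',\mathbf p')=t(i',\mathbf p)\,t(i,\mathbf p')$
  for all indices $i,i'$ and all $(l-1)$-tuples $\mathbf p,\mathbf p'$. So the matrix
  $(t(i,\mathbf p))_{i,\mathbf p}$ has rank one. In other words,
  $t\in\zeta\otimes(\R^m)^{\otimes(l-1)}$ for some unit vector $\zeta\in\R^m$. By symmetry,
  $t$ is unchanged when the orthogonal projection onto $\R\zeta$ is applied in any one of
  the $l$ factors. Applying it in all factors shows that $t$ is a multiple of
  $\zeta^{\otimes l}$. Hence $w$ is a multiple of $\zeta^{[l]}$.
\end{proof}

\end{document}
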